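# Fundamental groups and fibrations of Kähler manifolds with almost nonnegative holomorphic sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matsumura proved that a compact Kähler manifold with holomorphic sectional curvature $H\ge0$ has virtually abelian fundamental group and fibres over a finite étale quotient of a torus. We weaken the sign condition in two ways. If $H\cdot\operatorname{diam}^2\ge-\varepsilon_n$, the fundamental group is still virtually abelian, and a cover of bounded degree fibres smoothly over a torus. If the pointwise minimum of $H$ has nonnegative integral, Matsumura's full conclusion holds. The first result rests on a volume doubling theorem that assumes only a lower bound on $H$.

## 1. Introduction

Manifolds are connected, and $n$ is the complex dimension. We write $H$ for the holomorphic sectional curvature and $\kappa(x)$ for its minimum at the point $x$.

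### Known results

Heier–Wong [HW], in the projective case, and Yang [Ya] proved that a compact Kähler manifold with $H>0$ is projective and rationally connected. Zhang–Zhang [ZZ1] extended this to quasi-positive $H$. The structure theorem for $H\ge0$ is due to Matsumura, first for projective manifolds [M1] and then in general.

**Theorem M** ([M2, Theorem 1.1]). *Let $X$ be a compact Kähler manifold with $H\ge0$. Then:*

*(a) $\pi_1(X)$ is virtually abelian;*

*(b) $X$ has a locally constant fibration onto a finite étale quotient of a torus, with rationally connected projective fibre.*

There are extensions to nonnegative mixed curvature [CLZ] and to nonnegative $k$-scalar curvature [ZZ2]. These also assume a sign at every point. Fan, Wang, Yang and Yau [FWYY, Problem 5.10(1)] asked whether $\int_X\kappa\,\omega^n>0$ implies that $X$ is projective and rationally connected.

For almost nonnegative sectional or Ricci curvature, fundamental groups are virtually nilpotent [FY, KW, BGT]. Those theorems do not apply here, because a lower bound on $H$ gives no lower bound on the Ricci curvature. The closest volume estimate I know is the sharp bound of Datar–Seshadri [DS] on the total volume of a compact Kähler manifold with a positive lower bound on $H$.

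### New results

**Theorem A.** *For every $n$ there are $\varepsilon_n>0$ and $m_n\in\mathbb N$ with the following property. Let $X$ be a compact Kähler $n$-manifold with*
$$H\cdot\operatorname{diam}(X)^2\ge-\varepsilon_n .$$

*(a) $\pi_1(X)$ contains $\mathbb Z^{2q}$ with finite index, for some $q\le n$.*

*(b) $X$ has an étale cover of degree at most $m_n$ whose Albanese map is a surjective holomorphic submersion. Its fibres are connected and have finite fundamental group.*

Nothing is assumed about the volume, the Kähler class or any other curvature.

**Theorem B.** *Let $(X,\omega)$ be a compact Kähler manifold with $n\ge2$ and*
$$\int_X\kappa\,\omega^n\ge0 .$$
*Then either $X$ is projective and rationally connected, or $\kappa\equiv0$. In both cases, conclusions (a) and (b) of Theorem M hold.*

This answers the question of [FWYY] affirmatively. (For $n=1$, use Gauss–Bonnet.)

The main ingredient of Theorem A is the following substitute for the Bishop–Gromov inequality.

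**Theorem C.** *There is a constant $D_n$ with the following property. If $M$ is a complete Kähler $n$-manifold and $H\ge-(10s)^{-2}$ on $B(x,10s)$, then*
$$\operatorname{vol}B(x,2s)\le D_n\operatorname{vol}B(x,s).$$

It also gives information on fundamental groups without compactness.

**Corollary D.** *Let $M$ be a complete Kähler $n$-manifold.*

*(i) If $H\ge0$, every finitely generated subgroup of $\pi_1(M)$ is virtually nilpotent.*

*(ii) If $H\ge-1$, the loops at any point $x$ of length less than a constant $\mu_n>0$ generate a virtually nilpotent subgroup of $\pi_1(M,x)$.*

Section 6 contains two examples. The first satisfies the hypothesis of Theorem A but has no Kähler metric with $H\ge0$. It shows that "submersion" cannot be improved to "locally trivial fibration". The second shows that Theorem M(b) fails for conformally Kähler metrics. It also disproves Yang's conjecture, recorded in [ZZ1, ZZ2], that a compact Kähler manifold carrying a Hermitian metric with quasi-positive $H$ is rationally connected.

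I do not know whether the fibres in Theorem A must be rationally connected. The constant $\varepsilon_n$ is ineffective because it depends on [BGT]. Theorem M is not used for Theorems A and C. In Theorem B it is used only after $\kappa\equiv0$ has been proved.

### Conventions

For a real unit vector $e$, $H(e)$ is the sectional curvature of the plane spanned by $e$ and $Je$. It equals $R(v,\bar v,v,\bar v)$ for $v=(e-iJe)/\sqrt2$. We put $d^cu=-du\circ J$, so that $dd^c=2i\partial\bar\partial$ and
$$dd^cu(e,Je)=\nabla^2u(e,e)+\nabla^2u(Je,Je),\qquad 0\le du\wedge d^cu\le|du|^2\omega .$$
For a real $(1,1)$-form $\theta$ we write $\theta_\varphi=\theta+dd^c\varphi$.

## 2. A radial maximum principle

The following lemma is the mechanism behind G. Liu's three-circle theorem [Liu].

**Lemma 2.1.** *Let $M$ be complete Kähler, let $r=d(x,\cdot)$, and suppose $H\ge-k^2$ on $B(x,R)$, with $k>0$. Let $y$ be a point with $0<\ell:=r(y)<R$. Suppose that $u$ is $C^2$ near $y$, that $b$ is $C^2$ near $\ell$ with $b'(\ell)>0$, and that $u-b(r)$ has a local maximum at $y$. Then some unit vector $e$ at $y$ satisfies*
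$$dd^cu(e,Je)\le b''(\ell)+k\coth(k\ell)\,b'(\ell).$$

*Proof.* Let $\gamma:[0,\ell]\to M$ be a minimizing unit speed geodesic from $x$ to $y$, and put $e=\gamma'(\ell)$. For small $t>0$, the function $r_t=t+d(\gamma(t),\cdot)$ is smooth near $y$. It satisfies $r_t\ge r$, with equality at $y$. Hence $u-b(r_t)$ has a local maximum at $y$.

At $y$ we have $\nabla r_t=e$ and $\nabla^2r_t(e,e)=0$. The field $J\gamma'$ is parallel, so the index form of
$$\frac{\sinh k(s-t)}{\sinh k(\ell-t)}\,J\gamma'(s),\qquad t\le s\le \ell,$$
involves only the curvature $H(\gamma')$. The index lemma gives $\nabla^2r_t(Je,Je)\le k\coth k(\ell-t)$. Apply the second derivative test and let $t\to0$. ∎

**Proposition 2.2.** *Let $X$ be compact Kähler with $H\cdot\operatorname{diam}(X)^2\ge-1/256$. Then a nonzero holomorphic $1$-form on $X$ has no zeros. The Albanese map is a surjective submersion with connected fibres.*

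*Proof.* Scale so that the diameter is $1$, and put $k=1/16$. Suppose that a nonzero holomorphic $1$-form has a zero. The form is closed, so on the universal cover it equals $df$, where $f$ is holomorphic and vanishes to order at least $2$ at some point $x$. Put $M(t)=\max_{\bar B(x,t)}|f|>0$.

For each deck transformation $\gamma$, the function $f\circ\gamma-f$ is constant. Any two points $y,y'$ at distance at most $1$ can be moved into $\bar B(x,2)$ by a single deck transformation. Hence $|f(y)-f(y')|\le2M(2)$. Subdividing geodesics gives
$$M(16)\le32\,M(2).\tag{2.1}$$

Fix $0<\nu<2$ and put $b(t)=\nu\log\tanh(kt/2)-\eta t^2$. For small $\eta>0$ we have, on $(0,16]$,
$$b'>0,\qquad b''+k\coth(kt)\,b'=-2\eta\,(1+kt\coth kt)<0 .$$
The function $\log|f|-b(r)$ tends to $-\infty$ at $x$ and at the other zeros of $f$. Elsewhere $\log|f|$ is pluriharmonic. By Lemma 2.1, the maximum of $\log|f|-b(r)$ over $\bar B(x,16)$ is attained where $r=16$. Therefore $\log M(2)-b(2)\le\log M(16)-b(16)$. Letting $\eta\to0$ and $\nu\to2$ gives
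$$\frac{M(16)}{M(2)}\ge\frac{\tanh^2(1/2)}{\tanh^2(1/16)}>50,$$
which contradicts (2.1).

So no nonzero holomorphic $1$-form has a zero. This says exactly that the Albanese map is a submersion. Its image is then open and closed, and it is a $C^\infty$ fibre bundle. It is surjective on fundamental groups, so its fibres are connected. ∎

## 3. Volume doubling

The idea is to construct a bounded $\omega$-plurisubharmonic function that is close to $-1$ on a small ball. Outside a slightly larger ball, its Monge–Ampère measure will be small wherever the function is negative. Lemma 2.1 forces it to be negative on a large ball. A comparison of masses then bounds the volume of the large ball by the Monge–Ampère mass near the small one.

We need two integral estimates, neither of which involves curvature. The first is an inequality of Chern–Levine–Nirenberg type that uses only Lipschitz cutoffs.

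**Lemma 3.1.** *Let $(M,\omega)$ be complete Kähler and $0<s<s'$. Let $\varphi$ be smooth near $\bar B(x,s')$, with $|\varphi|\le1$ and $\omega_\varphi\ge0$. Then*
$$\int_{B(x,s)}\omega_\varphi^n\le e^{2n}\Big(1+\frac{n^2}{(s'-s)^2}\Big)^n\int_{B(x,s')}\omega^n .$$

*Proof.* Let $T=\omega_\varphi^j\wedge\omega^{n-1-j}$, and let $\chi$ be a Lipschitz function vanishing outside $B(x,s')$. We have $dd^ce^\varphi=e^\varphi(\omega_\varphi-\omega+d\varphi\wedge d^c\varphi)$. Stokes' theorem and Cauchy–Schwarz give
$$\begin{aligned}
\int\chi^2e^\varphi(\omega_\varphi-\omega+d\varphi\wedge d^c\varphi)\wedge T
&=-2\int\chi e^\varphi\, d\chi\wedge d^c\varphi\wedge T\\
&\le\int e^\varphi(\chi^2d\varphi\wedge d^c\varphi+d\chi\wedge d^c\chi)\wedge T .
\end{aligned}$$
Hence
$$\int\chi^2\omega_\varphi\wedge T\le e^2\int(\chi^2+|d\chi|^2)\,\omega\wedge T .$$
Apply this for $j=n-1,\dots,0$, with radial cutoffs between concentric balls whose radii increase in steps of $(s'-s)/n$. ∎

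The second is a comparison of masses that tolerates a small torsion.

**Lemma 3.2.** *Let $\omega$ be a Kähler form on a manifold $\Omega$, and let $\theta=e^f\omega$ with $f$ smooth and $|df|_\theta\le\delta:=n^{-3/2}$. Let $\varphi$ be smooth with $\theta_\varphi\ge0$, and let $c\in\mathbb R$. Suppose that $v=\max(-c-\varphi,0)$ has compact support and $v\le1$. Then*
$$\int v^2\theta_\varphi^n\ge\frac23\int v^2\theta^n .$$

*Proof.* Put $I_j=\int v^2\theta_\varphi^j\wedge\theta^{n-j}$ for $0\le j\le n$, and $I=\max_jI_j$. For $0\le j\le n-1$ put
$$S_j=\theta_\varphi^j\wedge\theta^{n-1-j},\qquad E_j=\int v\,dv\wedge d^cv\wedge S_j\ge0,\qquad E=\sum_jE_j .$$
Since $d\theta_\varphi=d\theta=df\wedge\theta$, we have $dS_j=df\wedge\big(jS_{j-1}+(n-1-j)S_j\big)$. The function $v^2$ is $C^1$, and $d\varphi=-dv$ on $\{v>0\}$. Stokes' theorem applied to $v^2d^c\varphi\wedge S_j$ gives
$$I_{j+1}-I_j=2E_j+e_j,\qquad e_j=\int v^2\,df\wedge d^cv\wedge\big(jS_{j-1}+(n-1-j)S_j\big).$$

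Each $S_j$ occurs in the terms $e_0,\dots,e_{n-1}$ with total coefficient at most $n$. By Cauchy–Schwarz,
$$n\Big|\int v^2\,df\wedge d^cv\wedge S_j\Big|\le E_j+\frac{n^2}4\int v^3\,df\wedge d^cf\wedge S_j\le E_j+\frac{n^2\delta^2}{4}I_j .$$
So $\sum_j|e_j|\le E+I/4$. It follows that
$$I\le I_0+3E+I/4,\qquad I_n\ge I_0+E-I/4 .$$
The first inequality says $I/4\le I_0/3+E$. Inserting this into the second gives $I_n\ge\frac23I_0$. ∎

We use the following existence theorem. It makes no convexity assumption on the boundary.

**Theorem** (Guan–Li [GL, Theorem 1.1]). *Let $(\bar\Omega,\theta)$ be a compact Hermitian manifold of dimension $n\ge2$ with smooth nonempty boundary, and let $\psi>0$ be smooth on $\bar\Omega\times\mathbb R$. Suppose that $\underline\varphi\in C^\infty(\bar\Omega)$ satisfies $\theta_{\underline\varphi}>0$ and $\theta_{\underline\varphi}^n\ge\psi(\cdot,\underline\varphi)\theta^n$. Then there is $\varphi\in C^\infty(\bar\Omega)$ with $\theta_\varphi>0$, $\theta_\varphi^n=\psi(\cdot,\varphi)\theta^n$, and $\varphi=\underline\varphi$ on $\partial\Omega$.*

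### Proof of Theorem C

**Step 0: reductions.** It suffices to prove the theorem for noncompact $M$ of dimension at least $2$, with $5s$ in place of $10s$ in the hypothesis. Indeed, for general $M$ we apply that statement to $M\times\mathbb C$ at the radii $s$ and $2s$. We then use
$$B_M(2s)\times B_{\mathbb C}(s)\subset B_{M\times\mathbb C}(4s),\qquad B_{M\times\mathbb C}(s)\subset B_M(s)\times B_{\mathbb C}(s).$$

So assume that $M$ is noncompact and $n\ge2$. Write $B(t)=B(x,t)$ and $r=d(x,\cdot)$. Put $a=1/100$ and rescale so that $s=4a$. The hypothesis becomes $H\ge-25$ on $B(1/5)$. We must bound $\operatorname{vol}B(8a)/\operatorname{vol}B(4a)$.

**Step 1: a domain with a subsolution.** We enlarge the metric conformally far from $x$. A similar device is used in Ricci flow [Ho].

By smoothing $r$, choose a smooth function $\rho$ with $|\rho-r|\le1$ and $|d\rho|\le2$. Put $L=8/\delta$, with $\delta$ as in Lemma 3.2. Choose a regular value $L'>L+3$ of $\rho$, and let $\Omega$ be the component of $\{\rho<L'\}$ containing $x$. Then $\bar\Omega$ is compact with smooth nonempty boundary, and $B(1)\subset\Omega\cap\{\rho<2\}$.

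Fix a smooth function $\underline\varphi:\bar\Omega\to[-1,0]$ equal to $-1$ on $\{\rho\le L+2\}$ and to $0$ on $\{\rho\ge L+3\}$. For $\eta\in(0,1)$ choose a smooth function $h:\mathbb R\to[\eta,1]$ with
$$h=1\text{ on }(-\infty,2],\qquad h=\eta\text{ on }[L+2,\infty),\qquad|h'|\le2/L .$$
Put $\theta=h(\rho)^{-2}\omega=e^f\omega$. Then $\theta=\omega$ on $B(1)$, and
$$|df|_\theta=2|h'(\rho)|\,|d\rho|_\omega\le\delta .$$
On the support of $dd^c\underline\varphi$ we have $\theta=\eta^{-2}\omega$. We can therefore fix $\eta$ so small that $\theta_{\underline\varphi}\ge\theta/2$ on $\bar\Omega$.

**Step 2: the equation.** Choose a smooth $w:M\to[-1,0]$ equal to $-1$ on $\bar B(a)$ and supported in $B(2a)$. Then $\underline\varphi\le w$. For every $\beta>0$, $\underline\varphi$ is thus a subsolution of
$$\theta_\varphi^n=2^{-n}e^{\beta(\varphi-w)}\theta^n\ \text{ in }\Omega,\qquad\varphi=0\ \text{ on }\partial\Omega.\tag{3.1}$$
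Let $\varphi$ be the solution given by Guan–Li. (Equations of this kind approximate plurisubharmonic envelopes; see Berman [Be].)

At an interior minimum of $\varphi-\underline\varphi$ we have $\theta_\varphi\ge\theta/2$. By (3.1), $\varphi\ge w\ge\underline\varphi$ at such a point. Hence $\varphi\ge\underline\varphi$ everywhere.

At an interior maximum of $\varphi-w$ we have $0<\theta_\varphi\le\theta_w$. So $e^{\beta(\varphi-w)}$ is bounded there independently of $\beta$. Put $\sigma=1/200$, and fix $\beta$ so large that
$$-1\le\varphi\le w+\sigma\quad\text{on }\bar\Omega.\tag{3.2}$$
The numbers $\eta$ and $\beta$ depend on $M$, but they do not enter the estimates below.

**Step 3: $\varphi$ is negative on $B(8a)$.** For $a\le t\le1/5$ put
$$b(t)=\sigma+\frac6{100}-\frac at-\frac{t^2}4 .$$
Then $b(a)>\sigma-1$ and $b(1/5)=\sigma$. By (3.2), $\varphi\le b(r)$ where $r=a$ and where $r=1/5$.

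On this interval $b'=a/t^2-t/2>0$ and $5\coth(5t)\le2/t$. Hence
$$b''+5\coth(5t)\,b'\le b''+\frac{2b'}t=-\frac32 .$$
On the other hand, $dd^c\varphi>-\omega$ on $B(1)$. By Lemma 2.1, $\varphi-b(r)$ has no local maximum in $\{a<r<1/5\}$. So $\varphi\le b(r)$ on this annulus. Since $b$ is increasing and $b(8a)<-6/100$, and since $\varphi\le\sigma-1$ on $\bar B(a)$, we obtain
$$\varphi\le-2c\ \text{ on }B(8a),\qquad c:=3/100.\tag{3.3}$$

**Step 4: comparison of masses.** Put $v=\max(-c-\varphi,0)$ and $I_0=\int_\Omega v^2\theta^n$. The function $v$ has compact support in $\Omega$, and $v\le1$. On $\{v>0\}\setminus B(2a)$ we have $w=0$ and $\varphi<0$, so $\theta_\varphi^n\le\theta^n/4$ by (3.1). Lemma 3.2 gives
$$\frac23I_0\le\int_\Omega v^2\theta_\varphi^n\le\int_{B(2a)}\omega_\varphi^n+\frac14I_0 .$$
Combining this with (3.3) and Lemma 3.1, we conclude that
$$c^2\int_{B(8a)}\omega^n\le I_0\le3\int_{B(2a)}\omega_\varphi^n\le3e^{2n}(1+2500n^2)^n\int_{B(4a)}\omega^n .$$
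This proves Theorem C. ∎

## 4. Fundamental groups

We use two results of Breuillard, Green and Tao.

**(BGT1)** [BGT, Corollary 1.7]. *For each $K\ge1$ there is an integer $m(K)\ge1$ with the following property. If a finite nonempty subset $U$ of a group satisfies $|U^2|\le K|U|$, then $U$ is covered by $m(K)$ right cosets of a subgroup $G$. The group $G$ has a finite normal subgroup $G_0$ such that $G/G_0$ is finitely generated and nilpotent.*

**(BGT2)** [BGT, Corollary 1.15]. *For each $K\geq 1$ there is $\mu(K)>0$ with the following property. Suppose that every ball of radius $4$ in a metric space is covered by $K$ balls of radius $1$. In any group acting discretely by isometries, the elements moving a given point by less than $\mu(K)$ generate a virtually nilpotent subgroup.*

### Proof of Theorem A

Put $m=m_n=m(D_n^2)$, $R=3m$ and $\varepsilon_n=(60m)^{-2}$. Scale $X$ to have diameter $1$.

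**Step 1: a finite-by-nilpotent subgroup of bounded index.** Let $\Gamma=\pi_1(X)$ act on the universal cover, fix a point $x$ there, and put
$$\Gamma(t)=\{\gamma\in\Gamma: d(x,\gamma x)\le t\}.$$
Subdividing geodesics shows that the symmetric set $S=\Gamma(3)$ generates $\Gamma$. There is a Borel fundamental domain contained in $\bar B(x,1)$. Therefore
$$|\Gamma(2R)|\operatorname{vol}X\le\operatorname{vol}B(x,2R+2),\qquad|\Gamma(R)|\operatorname{vol}X\ge\operatorname{vol}B(x,R-1).$$

We have $2R+2\le4(R-1)$ and $H\ge-(20R)^{-2}$. Two applications of Theorem C show that $U=\Gamma(R)$ satisfies $|U^2|\le D_n^2|U|$. Let $G$ and $G_0$ be given by (BGT1).

Since $S^m\subset U$, each of the $m+1$ sets $G\subset GS\subset\dots\subset GS^m$ consists of at most $m$ cosets. So $GS^j=GS^{j+1}$ for some $j<m$, and then $GS^j=\Gamma$. Hence $[\Gamma:G]\le m$.

**Step 2: the Albanese map.** Let $X_1\to X$ be the étale cover with fundamental group $G$. It is connected and is covered by at most $m$ closed unit balls. So $\operatorname{diam}X_1\le2m$, and $H\cdot\operatorname{diam}(X_1)^2\ge-1/900$.

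By Proposition 2.2, the Albanese map $\alpha:X_1\to T$ is a surjective submersion with connected fibres. Let $F$ be a fibre, $q=\dim T\le n$, and $\Lambda=\pi_1(T)\cong\mathbb Z^{2q}$. Since $\pi_2(T)=0$, there is an exact sequence
$$1\to\pi_1(F)\to G\to\Lambda\to1 .$$

**Step 3: $\pi_1(F)$ is finite.** This step follows Campana's argument for nilpotent Kähler groups [Ca]. As $\Lambda$ is torsion-free, $G_0\subset\pi_1(F)$. Put $\bar G=G/G_0$ and $P=\pi_1(F)/G_0$. Consider the five-term exact sequence
$$0\to H^1(\Lambda,\mathbb R)\to H^1(\bar G,\mathbb R)\to\operatorname{Hom}(P,\mathbb R)^\Lambda\to H^2(\Lambda,\mathbb R)\to H^2(\bar G,\mathbb R).$$

The map on $H^1$ is an isomorphism, because $\Lambda$ is $H_1(X_1,\mathbb Z)$ modulo torsion. The map on $H^2$ is injective, because its composite with $H^2(\bar G,\mathbb R)\to H^2(X_1,\mathbb R)$ is $\alpha^*$. Here $\alpha^*$ is injective because the fibre integral of $\alpha^*\xi\wedge\omega^{n-q}$ is a positive multiple of $\xi$. Hence $\operatorname{Hom}(P,\mathbb R)^\Lambda=0$.

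Since $\bar G$ is finitely generated and nilpotent, so is $P$, and $\Lambda$ acts unipotently on $\operatorname{Hom}(P,\mathbb R)$. A nonzero unipotent representation has a nonzero fixed vector, so $\operatorname{Hom}(P,\mathbb R)=0$. A finitely generated nilpotent group with finite abelianization is finite. Thus $P$ and $\pi_1(F)$ are finite. This proves (b).

**Step 4: proof of (a).** Let $l=|\pi_1(F)|$. The centralizer $C$ of $\pi_1(F)$ has finite index in $G$. Commutators of elements of $C$ lie in $\pi_1(F)$, so they are central in $C$. Hence $[g^l,g']=[g,g']^l=1$ for all $g,g'\in C$.

Lift a basis of the image of $C$ in $\Lambda$ to elements of $C$. Their $l$-th powers commute and generate a subgroup isomorphic to $\mathbb Z^{2q}$, of finite index in $G$. ∎

### Proof of Corollary D

(i) By Theorem C, balls in the universal cover have polynomial volume growth. Following Milnor, count the disjoint translates of a small ball. This shows that finitely generated subgroups of $\pi_1(M)$ have polynomial growth. They are virtually nilpotent by Gromov's theorem.

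(ii) Theorem C applies on the universal cover at all radii up to $1/10$. Put $s=1/100$, and take a maximal $s$-separated set $\{x_i\}$ in a ball $B(y,4s)$. The balls $B(x_i,s/2)$ are disjoint and lie in $B(y,5s)$. Moreover $B(y,5s)\subset B(x_i,16s)$ for each $i$. So there are at most $D_n^5$ points $x_i$, and the balls $B(x_i,s)$ cover $B(y,4s)$. Rescale and apply (BGT2). ∎

## 5. Proof of Theorem B

Let $(X,\omega)$ be compact Kähler. Let $\mathcal F\subset T_X$ be a foliation of codimension $p\ge1$, that is, a saturated coherent subsheaf closed under the Lie bracket. It is a subbundle on $X^\circ=X\setminus Z$, where $Z$ is analytic of codimension at least $2$. Put
$$Q=T_X/\mathcal F,\qquad\deg Q=2\pi n\,c_1(Q)\cdot[\omega]^{n-1}.$$

On $X^\circ$ let $N=\mathcal F^\perp$, with unitary basis $e_1,\dots,e_p$. For a $(1,0)$-vector $\xi$, let $A_\xi:\mathcal F\to N$ be the second fundamental form, $A_\xi w=(\nabla_\xi w)^\perp$. The Chern–Weil formula for saturated subsheaves ([Ko, Chapter V, §8], [Si, Lemma 3.2]) says that $|A|\in L^2(X^\circ)$ and
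$$\deg Q=\int_{X^\circ}\Big(\sum_{i=1}^p\operatorname{Ric}(e_i,\bar e_i)+|A|^2\Big)\omega^n.\tag{5.1}$$

The next lemma is related to Walczak's integral formula [Wa] and to the splitting of the Laplacian in [ZZ1]. Unlike the inequality in [ZZ1], it carries no weight, and this is what permits an integral hypothesis.

**Lemma 5.1.** *We have*
$$\int_{X^\circ}\sum_{i,j=1}^pR(e_i,\bar e_i,e_j,\bar e_j)\,\omega^n\le\deg Q .$$

*Proof.* For $p=n$ this is (5.1), so let $p<n$. Locally on $X^\circ$, the leaves are the fibres of a holomorphic submersion $(y_1,\dots,y_p)$. Put $\eta=dy_1\wedge\dots\wedge dy_p$ and $u=\log|\eta|^2$. Since $\eta$ is a holomorphic frame of $\det Q^*$, the curvature formula for a quotient bundle gives
$$\partial\bar\partial u(\xi,\bar\xi)=\sum_iR(\xi,\bar\xi,e_i,\bar e_i)+|A_\xi|^2.\tag{5.2}$$
Let $\Delta_Nu$ and $\Delta_{\mathcal F}u$ be the traces of (5.2) over $N$ and over $\mathcal F$. Both are globally defined on $X^\circ$ and integrable. By (5.1) and (5.2),
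$$\deg Q=\int(\Delta_Nu+\Delta_{\mathcal F}u)\,\omega^n,\qquad\Delta_Nu\ge\sum_{i,j}R(e_i,\bar e_i,e_j,\bar e_j).$$
It remains to show that $\int\Delta_{\mathcal F}u\,\omega^n\ge0$.

Put
$$\Xi=\frac{n!}{(n-p-1)!}\,e^{-u}\,i^{p^2}\eta\wedge\bar\eta\wedge\omega^{n-p-1},\qquad\Psi=i\bar\partial u\wedge\Xi .$$
The form $\Xi$ does not depend on the submersion. Changing the submersion adds to $u$ a function of $y$, and $\bar\partial$ of that function is killed by $\bar\eta$. So $\Psi$ is also globally defined on $X^\circ$.

The product of a $(1,1)$-form with $\Xi$ is its trace over $\mathcal F$ times $\omega^n$. Also $d\Xi=-du\wedge\Xi$. Hence
$$d\Psi=\big(\Delta_{\mathcal F}u-|\partial u|_{\mathcal F}|^2\big)\,\omega^n.\tag{5.3}$$

At a given point, choose the $y_i$ so that $dy_i(e_j)=\delta_{ij}$. For $w\in\mathcal F$, the symmetry of $\nabla dy_i$ gives
$$\partial u(w)=\sum_i(\nabla_wdy_i)(e_i)=\sum_i(\nabla_{e_i}dy_i)(w)=-\sum_i\langle A_{e_i}w,e_i\rangle .$$
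Thus $|\Psi|\le C|A|$ lies in $L^2$, and $d\Psi$ lies in $L^1$.

The $t$-neighbourhood of $Z$ has volume $O(t^4)$. So there are Lipschitz cutoffs $0\le\chi_t\le1$, compactly supported in $X^\circ$, with $\chi_t\to1$ on $X^\circ$ and $\|d\chi_t\|_{L^2}\to0$. It follows that $\int_{X^\circ}d\Psi=0$. Now (5.3) gives $\int\Delta_{\mathcal F}u\,\omega^n\ge0$. ∎

**Lemma 5.2.** *If $X$ is not a rationally connected projective manifold, it has a foliation with $p\ge1$ and $\deg Q\le0$.*

*Proof.* Suppose first that $X$ is not projective. By Kodaira's theorem it carries a nonzero holomorphic $2$-form $\sigma$. As $d\sigma=0$, the kernel $\mathcal F$ of $\sigma:T_X\to\Omega^1_X$ is a foliation, of some codimension $p=2k>0$. The form $\sigma^k$ is a nonzero section of $(\det Q)^*$ on $X^\circ$, and it extends across $Z$. Hence $\deg Q\le0$.

Suppose next that $X$ is projective. Let $f:X\dashrightarrow Y$ be its maximal rationally connected fibration, with $Y$ smooth and projective of dimension $p\ge1$. Then $Y$ is not uniruled [GHS], so $K_Y$ is pseudo-effective [BDPP]. Let $\mathcal F$ be the foliation defined by $f$. The pullback $f^*K_Y$, extended across the indeterminacy locus, is pseudo-effective and has a nonzero map to $(\det Q)^*$. Again $\deg Q\le0$. ∎

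*Proof of Theorem B.* If $X$ is projective and rationally connected, it is simply connected. Conclusions (a) and (b) of Theorem M then hold with the base a point.

Otherwise take $\mathcal F$ from Lemma 5.2. By Berger's formula, $\sum_{i,j}R(e_i,\bar e_i,e_j,\bar e_j)$ is $p(p+1)/2$ times the average of $H$ over the unit sphere of $N$. Lemma 5.1 gives
$$0\ge\deg Q\ge\int\sum_{i,j}R(e_i,\bar e_i,e_j,\bar e_j)\,\omega^n\ge\frac{p(p+1)}2\int\kappa\,\omega^n\ge0 .$$
So $\deg Q=0$ and $\int\kappa\,\omega^n=0$. Moreover $H(e)=\kappa$ for every unit vector $e\in N$, at every point of $X^\circ$.

Let $e\in N$ and $w\perp e$ be unit $(1,0)$-vectors. Average the inequality $R(\xi,\bar\xi,\xi,\bar\xi)\ge\kappa|\xi|^4$ over $\xi=e+\lambda w$ with $|\lambda|=t$. This gives
$$\kappa+4t^2R(e,\bar e,w,\bar w)+t^4H(w)\ge\kappa(1+t^2)^2 .$$
Letting $t\to0$, we obtain
$$R(e,\bar e,w,\bar w)\ge\kappa/2.\tag{5.4}$$
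Therefore $\operatorname{Ric}(e,\bar e)\ge(n+1)\kappa/2$. By (5.1),
$$0=\deg Q\ge\frac{p(n+1)}2\int\kappa\,\omega^n+\int|A|^2\omega^n=\int|A|^2\omega^n .$$
Hence $A=0$, and equality holds in (5.4) everywhere on $X^\circ$.

If $p<n$, take a unit vector $w\in\mathcal F$. The subbundle $\mathcal F$ is holomorphic and $A=0$, so $\mathcal F$ is parallel. It is thus preserved by the curvature operators, and
$$\kappa/2=R(e,\bar e,w,\bar w)=\langle R(e,\bar w)w,e\rangle=0 .$$
By continuity, $\kappa\equiv0$ on $X$.

If $p=n$, then $H$ is independent of the direction at each point. Since $n\ge2$, Schur's lemma shows that $\kappa$ is constant. Its integral vanishes, so again $\kappa\equiv0$.

In both cases $H\ge0$, and Theorem M applies. ∎

## 6. Two examples

### 6.1. The fibration in Theorem A need not be locally trivial

Let $f:X\to T$ be a holomorphic submersion from a compact manifold onto a flat torus $(T,\omega_T)$. Suppose that $\omega_0$ is a Kähler form whose restriction to every fibre has $H>0$. We claim that $\omega_\lambda=\omega_0+\lambda f^*\omega_T$ satisfies
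$$H\cdot\operatorname{diam}^2\ge-C/\lambda\qquad(\lambda\ge1).\tag{6.1}$$
The computation is of the kind used in [Hi, CH].

Use coordinates that include flat coordinates of $T$. The derivatives of the metric coefficients then do not depend on $\lambda$. For a constant vector $\xi$,
$$R^\lambda(\xi,\bar\xi,\xi,\bar\xi)=-\partial_\xi\partial_{\bar\xi}\,g_0(\xi,\bar\xi)+|\partial_\xi g_0(\xi,\bar\cdot\,)|^2_{\omega_\lambda}.$$
Restricting the last covector to the fibre can only decrease its norm. This gives a lower bound $P(\xi)$ that is homogeneous of degree $4$ and independent of $\lambda$. For vertical $\xi\ne0$, $P(\xi)$ is the curvature of the fibre, which is positive. By compactness,
$$P(\xi)\ge c|\xi|_{\omega_0}^4-C|df(\xi)|^4\tag{6.2}$$
for some $c,C>0$. As $|\xi|^2_{\omega_\lambda}\ge\lambda|df(\xi)|^2$, we get $H\ge-C\lambda^{-2}$. Since $\operatorname{diam}^2=O(\lambda)$, (6.1) follows.

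Now let $E$ be an elliptic curve and $o\in E$. The canonical section of $\mathcal O_E(o)$ and a generator of $H^1(\mathbb P^1,\mathcal O(-2))$ define an extension on $E\times\mathbb P^1$:
$$0\to\mathcal O_E(o)\boxtimes\mathcal O(-1)\to V\to\mathcal O_E\boxtimes\mathcal O(1)\to0 .$$
Put $X=\mathbb P(V)$. The fibre of $X\to E$ over $o$ is the Hirzebruch surface $\mathbb F_2$. All other fibres are $\mathbb P^1\times\mathbb P^1$.

Take a Kähler form on $X$ that restricts to Fubini–Study forms on the fibres of $X\to E\times\mathbb P^1$. Add $\mu\,\pi^*\omega_{FS}$, where $\pi:X\to\mathbb P^1$ is the projection. Repeat the computation above on each surface fibre, with $\pi$ in place of $f$ and with normal coordinates on $\mathbb P^1$. The lower bound (6.2) gains a term $c'\mu|d\pi(\xi)|^4$ with $c'>0$, and the constants are uniform over $E$. So all surface fibres have $H>0$ when $\mu$ is large.

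By (6.1), $X$ satisfies the hypothesis of Theorem A with arbitrarily small $\varepsilon$. Its maximal rationally connected fibration $X\to E$ is not locally trivial, and the same holds for every finite étale cover. By Theorem M, $X$ has no Kähler metric with $H\ge0$.

### 6.2. Theorem M(b) fails for conformally Kähler metrics

**Proposition 6.1.** *Let $L$ be a line bundle of negative degree on an elliptic curve $E$. Then $X=\mathbb P(\mathcal O\oplus L)$ has a conformally Kähler metric whose Chern holomorphic sectional curvature is nonnegative everywhere and positive outside two sections. The surface $X$ is not rationally connected, and $X\to E$ is not locally constant.*

*Proof.* Give $L$ a metric of constant curvature. Around any point of $E$ there are a flat coordinate $z$ centred at that point and a fibre coordinate $w$ in which the squared norm is $e^t=|w|^2e^{|z|^2}$. Put
$$\Phi(t)=3t+\log(1+e^t),\qquad\tau=\Phi'(t),\qquad\phi=\Phi''(t)=(\tau-3)(4-\tau).$$
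The form $\omega=i\partial\bar\partial\Phi(t)=3i\,dz\wedge d\bar z+i\partial\bar\partial\log(1+e^t)$ extends to a Kähler form on $X$. The function $\tau$ extends smoothly to $X$ with values in $[3,4]$. Below, primes on $\phi$ and $\phi/\tau$ denote $d/d\tau$.

Away from the zero and infinity sections, use the coordinates $z$ and $\zeta=\log w$. At $z=0$ let $\xi=a\partial_z+b\partial_\zeta$. Put $x=\tau|a|^2$ and $y=\phi|b|^2$, so that $|\xi|^2=x+y$. We have $\partial_\xi^2\Phi=\Phi''(t)(b+a\bar z)^2$. The curvature formula $R=-\partial_{\bar\xi}^2\partial_\xi^2\Phi+|\bar\partial\,\partial_\xi^2\Phi|^2$ gives
$$R(\xi,\bar\xi,\xi,\bar\xi)=-\frac{2\phi}{\tau^2}x^2-4\Big(\frac\phi\tau\Big)'xy-\phi''y^2 .$$
Also
$$\partial\bar\partial\log\tau\,(\xi,\bar\xi)=\frac\phi{\tau^2}x+\Big(\frac\phi\tau\Big)'y,\qquad\phi''=-2,\qquad\Big(\frac\phi\tau\Big)'=\frac{12}{\tau^2}-1 .$$
The Chern curvature $\tilde R$ of $\tau^{-4}\omega$ therefore satisfies
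$$\begin{aligned}
\tau^4\tilde R(\xi,\bar\xi,\xi,\bar\xi)&=R(\xi,\bar\xi,\xi,\bar\xi)+4(x+y)\,\partial\bar\partial\log\tau\,(\xi,\bar\xi)\\
&=\frac{2\phi}{\tau^2}x^2+\frac{4\phi}{\tau^2}xy+\Big(\frac{48}{\tau^2}-2\Big)y^2 .
\end{aligned}$$
This is positive for $3<\tau<4$ and $\xi\ne0$. By continuity, the holomorphic sectional curvature is nonnegative on all of $X$.

Since $X$ maps onto $E$, it is not rationally connected. If $X\to E$ were locally constant, $\partial_z$ would lift to a holomorphic vector field on $X$. Its flow would preserve the zero section, which has negative self-intersection. The normal bundle $L$ of that section would then be invariant under all translations of $E$. This is impossible because $\deg L\ne0$. ∎
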